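\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\N}{\mathbb N}
\renewcommand{\P}{\mathbb P}
\newcommand{\sB}{\mathcal B}
\newcommand{\sC}{\mathcal C}
\newcommand{\sF}{\mathcal F}
\newcommand{\sK}{\mathcal K}
\newcommand{\sL}{\mathcal L}
\newcommand{\sM}{\mathcal M}
\newcommand{\sR}{\mathcal R}
\newcommand{\sS}{\mathcal S}
\newcommand{\sW}{\mathcal W}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\bif}{\mathrm{bif}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}

\begin{document}

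\title{Local DAO for rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that the postcritically finite parameters of a holomorphic family of rational maps contain a dense subset of the support of its non-zero bifurcation measure. We prove that the family is then algebraic and defined by critical orbit relations. This local form of the dynamical Andr\'e--Oort (DAO) theorem holds in every degree and dimension. We also give a partial answer to DeMarco's question on critical points with equal bifurcation loci.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of the main results}
Let $\sM_d$ be the moduli space of rational maps of degree $d\geq2$. Its special points are the \emph{postcritically finite} (PCF) maps, for which every critical point is preperiodic. The dynamical Andr\'e--Oort conjecture of Baker and DeMarco \cite{BD}, now a theorem of Ji and Xie \cite{JXcurves,JXdao}, describes the algebraic subvarieties of $\sM_d$ in which these points are Zariski dense.

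The proof uses heights, so it does not apply to transcendental families. For such families Zariski density is also too weak a hypothesis, since every discrete sequence in $\sM_2\simeq\C^2$ lies on an entire curve. Special subvarieties have a stronger property, which makes sense locally: the PCF maps in the support of the bifurcation measure are dense in that support. We show that this property characterizes them among all holomorphic families.

Let $(f_t)_{t\in X}$ be a holomorphic family of degree $d$ over a connected complex manifold of dimension $m\geq1$, with marked critical points $c_1,\dots,c_{2d-2}$. Let $T_i$ be the bifurcation current of $c_i$, and set
$$\mu_{\bif}:=\Big(\sum_iT_i\Big)^m,\qquad \sS=\sS(X):=\supp\mu_{\bif}.$$
A critical point is \emph{free} if it is not persistently preperiodic. Two free critical points are \emph{related} if, at the generic point of the Zariski closure of the family, the pair lies on an algebraic curve in $\P^1\times\P^1$ invariant under an iterate of $f\times f$ (see Section \ref{secrel}). The family is \emph{special} if there are at most $m$ free critical points such that every free critical point is related to one of them.

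\begin{thm}[Local DAO]\label{main}
Assume that $\mu_{\bif}\neq0$. The following are equivalent.
\begin{enumerate}
\item[(i)] For some open set $W$ meeting $\sS$, the PCF parameters in $\sS\cap W$ are dense in $\sS\cap W$.
\item[(ii)] The family is special.
\item[(iii)] The PCF parameters in $\sS$ are dense in $\sS$.
\end{enumerate}
In this case the image of $X$ in $\sM_d$ lies in an algebraic subvariety of dimension $m$.
\end{thm}

We deduce this from a statement that involves a single PCF parameter. Call a map \emph{exceptional} if it is conjugate to a monomial, $\pm$Chebyshev or Latt\`es map. A critical point is \emph{attracted} at $t$ if its orbit converges to an attracting cycle of $f_t$.

\begin{thm}\label{attr}
Assume that $X\to\sM_d$ has discrete fibers, and let $t_0\in\sS$ be a non-exceptional PCF parameter. If the family is not special, then every neighborhood of $t_0$ contains a parameter of $\sS$ at which a free critical point is attracted.
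\end{thm}

\subsection{Critical points with the same bifurcation locus}
Write $\sB(c_i):=\supp T_i$. DeMarco asked the following \cite[Question 2.5]{DeM18}, and suggested that the answer might be an orbit relation.

\begin{que}\label{qdem}
What does the equality $\sB(c_1)=\sB(c_2)\neq\emptyset$ imply about $c_1$ and $c_2$? Are $T_1$ and $T_2$ proportional?
\end{que}

\begin{thm}\label{loci}
Assume that $\sB(c_1)=\sB(c_2)$ and that this set contains a non-exceptional PCF parameter $t_0$. If $f_{t_0}$ has empty Fatou set, assume also that every free critical point has this same bifurcation locus. Then $c_1$ and $c_2$ are related, and $T_1$ and $T_2$ are proportional.
\end{thm}

The additional assumption is automatic when $d=2$. We do not answer Question \ref{qdem} in general. In all three theorems we need a PCF parameter inside the bifurcation locus, and we do not know whether hyperbolic PCF parameters accumulating on it would suffice.

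\subsection{Previous results}
DAO was proved by Baker and DeMarco \cite{BD} for polynomial families over the affine line, and by Favre and Gauthier \cite{FG} for all curves of polynomials. Ji and Xie proved it for curves of rational maps \cite{JXcurves} and then in general \cite{JXdao}. The last paper also shows that critical points with proportional non-zero \emph{currents} are related, for algebraic families of dimension at least two in moduli. See also DeMarco--Mavraki \cite{DM}.

As far as we know, earlier theorems that start from bifurcation \emph{sets} concern polynomials, where one can use the escape region. In \cite{BD,FG}, under assumptions on the base curve, the equality of two connectedness loci gives an orbit relation. Luo \cite{Luo} proved that the boundary of the Mandelbrot set has no non-trivial local conformal symmetry. Gauthier and Vigny \cite{GV} studied local symmetries between bifurcation measures of polynomial families.

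The implication (ii)$\Rightarrow$(iii) of Theorem \ref{main} is essentially known, see \cite{BE09,DeM16,Duj}. The new implication is (i)$\Rightarrow$(ii).

\subsection{Sketch of the proofs}
Most of the work is for a disk centered at a PCF map $g$. By Tan Lei's similarity \cite{Tan}, a bifurcation locus looks like the Julia set of $g$ on small scales. The main difficulty is the case where this Julia set is the whole sphere. The rescaled loci then fill the plane, and we have no measures to compare.

\subsubsection*{Step 1: Rigidity}
We look at the holes of the bifurcation locus, which are invisible in the limit. The largest ones, up to a bounded factor, sit where the critical orbits pass near critical points. If several critical points share their holes, their rescaled orbits must therefore be precritical at the same places, with comparable depths. This condition admits no deformation. When the Fatou set of $g$ is non-empty, we use a theorem of Levin instead. See Sections \ref{secwin} and \ref{secrig}.

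\subsubsection*{Step 2: A horseshoe}
We magnify repeatedly, keeping all orbits away from the critical set. By Step 1 only finitely many curves appear, and one of them returns to itself in two ways. See Section \ref{sechorse}.

\subsubsection*{Step 3: Relations}
The horseshoe gives a Cantor set of parameters at which the critical orbits are matched by a conformal conjugacy. Such a conjugacy is algebraic. See Section \ref{secprop}.

\subsubsection*{Step 4: Higher dimension}
In Section \ref{secmain} we argue by induction, using hypersurfaces on which a critical point is preperiodic.

\section{Bifurcation currents and relations}

Derivatives and distances on $\P^1$ are spherical unless a coordinate is specified. We write $\D$ for the unit disk and $\mu_F$ for the measure of maximal entropy of a rational map $F$.

\subsection{Marked points}
We recall some facts from \cite{DeM03,DF}. Let $T_f$ be the relative Green current on $X\times\P^1$. It has continuous potentials, and its slices are the measures $\mu_{f_t}$. For a \emph{marked point} $a:X\to\P^1$, let $f^n(a)$ be the marked point $t\mapsto f_t^n(a(t))$, and let $T_a$ be the pull-back of $T_f$ by the graph of $a$. Then $T_{f^n(a)}=d^nT_a$ and $T_a\wedge T_a=0$. Products of such currents give no mass to proper analytic subsets. The point $a$ is \emph{passive} at $t$ if $(f^n(a))_n$ is normal near $t$. This is equivalent to $t\notin\supp T_a$.

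Suppose that $f^n(a)(t_0)=p(t_0)$ for a repelling periodic point $p(t)$. The \emph{landing function} $u(t)$ is the linearizing coordinate of $f^n(a)(t)$ at $p(t)$. Then
\begin{equation}\label{land}
a\text{ is passive at }t_0\iff u\equiv0\iff a\text{ is not free}.
\end{equation}
A parameter is \emph{transversal} for $m$ critical points if they land there on repelling cycles and their landing functions form a coordinate system.

\begin{thm}[{\cite{BE09}, \cite[Theorem 6.2]{Gau}, \cite[Theorem 0.1]{Duj}}]\label{supp}
If $c_1,\dots,c_m$ land on repelling cycles at $t$, and $t$ is an isolated common zero of their landing functions, then $t\in\supp(T_1\wedge\dots\wedge T_m)$. The parameters transversal for $c_1,\dots,c_m$ are dense in this support.
\end{thm}

In particular the transversal parameters form a dense subset of $\sS$.

\subsection{Two rigidity theorems}
The exceptional maps are PCF and form a Zariski closed subset of $\sM_d$. By Thurston's theorem \cite{DH}, the other PCF maps form a countable subset of $\sM_d$.

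\begin{thm}[{Levin \cite{Lev}, see \cite[Theorem 2.1]{DFG}}]\label{levin}
Let $F$ be non-exceptional with Julia set $J$, and let $U$ be a domain meeting $J$. Consider a normal family of holomorphic maps $\sigma:U\to\P^1$ with $\sigma^{-1}(J)=J\cap U$ and with no constant limit. If $J$ is the sphere, a circle or a segment, assume that each $\sigma^*\mu_F$ is proportional to $\mu_F$. Then the family is finite.
\end{thm}

If the Julia set of a PCF map is a circle or a segment, then the centers of its Fatou components form a totally invariant set of one or two points, and the map is exceptional.

\subsection{Relations}\label{secrel}
A \emph{relation} for $F$ is an algebraic curve $\Gamma\subset\P^1\times\P^1$, without horizontal or vertical components, such that $(F^n\times F^n)(\Gamma)\subset\Gamma$ for some $n\geq1$. Its preimage under $F^k\times F^l$ is again a relation. For $(x,y)\in\Gamma$, the point $x$ is preperiodic if and only if $y$ is.

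In the variety of critically marked rational maps, let $Z$ be the Zariski closure of the set of all conjugates of the $f_t$. It is irreducible. Two free critical points are \emph{related} if the pair lies on a relation at the geometric generic point of $Z$. This is unaffected by shrinking $X$.

\begin{lem}\label{rel}
Let $c_i,c_j$ be free.
\begin{enumerate}
\item[(a)] Suppose that $(c_i(t),c_j(t))$ lies on a relation for $f_t$, for a set of $t$ not contained in a countable union of proper analytic subsets. Then $c_i$ and $c_j$ are related.
\item[(b)] If they are related, then the pair lies on a relation at every point of a dense Zariski open subset of $Z$.
\item[(c)] If they are related and some $f_t$ is non-exceptional, then $T_i$ is a positive multiple of $T_j$.
\end{enumerate}
\end{lem}
\begin{proof}
Fix $n$ and the degree of $\Gamma$. The points of $Z$ where the pair lies on such a relation form a constructible set. This gives (a) and (b).

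Part (c) is well known. After iterating, we may assume that $\Gamma$ is irreducible. Its normalization carries an endomorphism $h$ of degree $d^n$, which the two projections $A,B$ semiconjugate to $f^n$. The normalization is rational, since $f$ is not a Latt\`es map. Locally, off a proper analytic subset, $h,A,B$ vary holomorphically and the iterated pair is $(A(b),B(b))$ for a marked point $b$. We conclude from $A^*T_f=(\deg A)T_h$ and $B^*T_f=(\deg B)T_h$.
\end{proof}

\begin{lem}\label{special}
Assume that the family is special and that $T_1\wedge\dots\wedge T_m\neq0$.
\begin{enumerate}
\item[(a)] The current of each free critical point is a positive multiple of one of $T_1,\dots,T_m$.
\item[(b)] Outside a proper analytic subset, every transversal parameter is PCF.
\item[(c)] The Zariski closure of the image of $X$ in $\sM_d$ has dimension $m$.
\end{enumerate}
\end{lem}
\begin{proof}
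Call representatives the critical points in the definition of a special family. By Lemma \ref{rel}(c) and $T_a\wedge T_a=0$, any $m$ critical points whose currents have a non-zero product are related to $m$ different representatives. This gives (a).

Let $Z^0\subset Z$ be an open set as in Lemma \ref{rel}(b), valid for all related pairs and invariant under conjugacy. At a point of $Z^0$ where such $m$ critical points are preperiodic, the representatives are preperiodic, so the map is PCF. With Theorem \ref{supp} this gives (b).

Take a non-exceptional transversal parameter over $Z^0$. Its $m$ preperiodicity equations define a germ in $Z$ of dimension at least $\dim Z-m$, consisting of PCF maps. By Thurston's theorem this dimension is at most $3=\dim\mathrm{PGL}_2$. So the image of $Z$ in $\sM_d$ has dimension at most $m$. Equality holds because $\mu_{\bif}\neq0$ forces $X\to\sM_d$ to be generically finite.
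\end{proof}

\section{Windows in the parameter disk}\label{secwin}

The goal of Sections \ref{secwin} to \ref{secprop} is the following result.

\begin{thm}\label{disk}
Let $X=\D$, and assume that $g:=f_0$ is PCF and non-exceptional, with Julia set $J$. Let $I$ be a non-empty set of free critical points such that:
\begin{enumerate}
\item[(H1)] at $t=0$ they all lie in $J$;
\item[(H2)] if one of them is attracted at $t$, then all of them are passive at $t$;
\item[(H3)] if $J=\P^1$, then $I$ contains all free critical points.
\end{enumerate}
Then any two elements of $I$ are related.
\end{thm}

By Lemma \ref{rel}(a), we may shrink the disk and replace $t$ by a power of $t$. Let $\sC$ be the critical set of $g$, let $P$ be its postcritical set, and put $Q:=\sC\cup P$. We assume that $\infty\notin Q$. Fix $N\geq1$ such that $g^N(\sC)$ consists of periodic points.

We choose marked points $y_1,\dots,y_q$ as follows. If $J\neq\P^1$, they are the $f^N(c)$ with $c\in I$. If $J=\P^1$, consider the critical points of $f_t^N$ that tend to $\sC$ as $t\to0$. After a base change they are holomorphic functions $w_\al(t)$, which we list with multiplicity. Each $y_\al:=f^N(w_\al)$ is an iterate of a marked critical point. We number them so that $y_1,\dots,y_q$ are the free ones. By \eqref{land}, the others are repelling periodic points.

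In both cases the list $y_1,\dots,y_q$ contains $f^N(c)$ for every $c\in I$, it satisfies (H2), and each $y_\al(0)$ is a repelling periodic point.

\begin{lem}\label{expand}
For each $\eta>0$ there are $\Lambda>1$ and $r_1>0$ with the following property. Let $t$ be small, and let $x,\dots,f_t^{n-1}(x)$ be at distance at least $\eta$ from $\sC$. Then $D:=|Df_t^n(x)|\gtrsim\Lambda^n$, and on $B(x,r_1/D)$ the map $f_t^n$ multiplies distances by a factor comparable to $D$.
\end{lem}
\begin{proof}
The points whose $g$-orbit stays at distance at least $\eta/2$ from $\sC$ form a compact subset of $J$. It is expanding by Ma\~n\'e's theorem \cite{Man}. By compactness, all orbit segments of some fixed length that satisfy the hypothesis have derivative larger than $2$. The second assertion is the usual distortion estimate.
\end{proof}

\begin{defi}
An \emph{$\eta$-window} is a holomorphic map $\chi:\D\to\D\setminus\{0\}$, together with integers $n_1,\dots,n_q\geq0$, such that for every $\al\leq q$ the following hold on $\D$:
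\begin{enumerate}
\item[(W1)] $|\chi'|\leq|\chi|$ and $n_\al|\chi'|\leq1$;
\item[(W2)] $f^k(y_\al)\circ\chi$ is at distance at least $\eta$ from $\sC$ for $k<n_\al$;
\item[(W3)] $\phi_\al:=f^{n_\al}(y_\al)\circ\chi$ satisfies $|\phi_\al'|\leq1$.
\end{enumerate}
Its \emph{picture} is $\phi=(\phi_1,\dots,\phi_q)$. Let $\sL_\eta$ be the set of tuples with non-constant components that are locally uniform limits of pictures of $\eta$-windows with $\chi(0)\to0$.
\end{defi}

Along such a sequence every $n_\al$ tends to infinity. A limit of elements of $\sL_\eta$ is in $\sL_\eta$ if its components are non-constant. We always take $\eta$ smaller than the distance from $\sC$ to the repelling cycles in $P$.

A tuple $\psi$ of non-constant maps $\D\to\P^1$ is \emph{balanced} if $J_\psi:=\psi_\al^{-1}(J)$ is non-empty and independent of $\al$.

\begin{lem}\label{first}
For $\psi\in\sL_\eta$, the set $\psi_\al^{-1}(J)$ is independent of $\al$. For small $\eta$, the set $\sL_\eta$ contains a balanced tuple.
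\end{lem}
\begin{proof}
Suppose that $\psi_\al$ maps a closed disk $\overline\Delta$ into the Fatou set. For all late windows $y_\al$ is attracted on $\chi(\Delta)$, so each $y_\be$ is passive there. By \eqref{land} and Hurwitz's theorem, the open set $\psi_\be(\Delta)$ contains no repelling periodic point. Hence it misses $J$.

The measure $T_{y_1}$ has no atoms, so its support contains non-zero parameters $t_j\to0$. Put $\chi_j(\zeta)=t_j(1+\zeta/2)$. The landing function of $y_\al$ has a finite order $m_\al$ at $0$. Follow $y_\al(t_j)$ until it is at a small fixed distance from its cycle. This takes a time $n_\al=O(\log|t_j|^{-1})$, and defines windows. In linearizing coordinates, a subsequence of the pictures converges to $(b_\al(1+\zeta/2)^{m_\al})_\al$ with all $b_\al\neq0$. The first component sends $0$ into $J$, since $y_1$ is not attracted at $t_j$.
\end{proof}

\section{Rigidity of the limit pictures}\label{secrig}

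In this section we prove that the curves parametrized by $\sL_\eta$ cannot be deformed.

\begin{pro}\label{rigid}
Let $\psi\in\sL_\eta$ have injective components, with $\psi_1(0)\in J$, and let $r<1$. Every $\tilde\psi\in\sL_\eta$ close enough to $\psi$ satisfies $\tilde\psi=\psi\circ h$ on $r\D$, where $h=\psi_1^{-1}\circ\tilde\psi_1$.
\end{pro}

\begin{proof}[Proof when $J\neq\P^1$]
Let $\psi^{(j)}\to\psi$ in $\sL_\eta$. By Lemma \ref{first}, Theorem \ref{levin} applies to the maps $\psi_\al^{(j)}\circ(\psi_1^{(j)})^{-1}$ near $\psi_1(0)$. So they equal $\psi_\al\circ\psi_1^{-1}$ for large $j$.
\end{proof}

In the rest of this section $J=\P^1$.

\subsection{Precritical points}

\begin{lem}\label{precrit}
There is $K>1$ such that:
\begin{enumerate}
\item[(a)] if $\sup_n|Dg^n(x)|\leq R$ with $R\geq2$, then $g^k(x)\in Q$ for all $k\geq K\log R$, and the orbit of $x$ meets $\sC$;
\item[(b)] distinct points of $g^{-k}(Q)$ are at distance at least $K^{-k-1}$;
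\item[(c)] for each disk $U$ and each $c\in\sC$, $\liminf_k d^{-k}\#(U\cap g^{-k}(c))>0$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The map $g$ expands an orbifold metric by a factor $\Lambda_0>1$ \cite[\S19]{Mil}. This metric is bounded below by a multiple of the spherical metric, and is comparable to it away from $P$. Suppose that $g^k(x)\notin Q$. Since the cycles in $P$ are repelling, the orbit lies outside a fixed neighborhood of $P$ at some time $n\geq k$, without having met $P$ before. Then $R\geq|Dg^n(x)|\gtrsim\Lambda_0^k$. So the orbit enters $Q$ within the stated time. It then lands on a repelling cycle, and the derivative stays bounded only if the orbit has met $\sC$.

(b) Let $x\neq x'$ be close points of $g^{-k}(Q)$. If their images differ, then $d(x,x')\gtrsim d(g(x),g(x'))$. Otherwise both are near some $c\in\sC$, and $d(x,x')\gtrsim d(x,c)\gtrsim d(g(x),g(c))>0$. We conclude by induction.

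(c) Some iterate maps $U$ onto $\P^1$, and the local degrees of the iterates of $g$ are bounded.
\end{proof}

\subsection{The size of the holes}
Fix $\eta$. Implicit constants depend only on $\eta$ and on the family. Consider an $\eta$-window with $|\chi(0)|$ small and $n_1,\dots,n_q$ large. We regard $f$, $w_\al$ and $y_\al$ as functions of $\zeta\in\D$ through $\chi$.

Write $\be\sim\al$ if $w_\be$ and $w_\al$ agree at $t=0$. Near this common point of $\sC$,
\begin{equation}\label{prod}
|Df^N(z)|\asymp\prod_{\be\sim\al}|z-w_\be|.
\end{equation}
Evaluating at $\zeta=0$, set
$$\Pi_\al(r):=\prod_{\be\sim\al}\max(r,|w_\al-w_\be|),\qquad D_{\al,k}:=|Df^k(y_\al)|.$$
Each $w_\al-w_\be$ is zero or comparable to a power of $t$. So by (W1), evaluating $\Pi_\al$ at another $\zeta$ changes it by a bounded factor. Note that $\Pi_\al(r)/r$ is non-decreasing.

Let $\ep$ be the least positive number such that
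\begin{equation}\label{eps}
D_{\al,n_\al}\Pi_\al(\ep)\geq1
\end{equation}
for all $\al\leq q$. An index for which equality holds is called \emph{leading}. By Lemma \ref{expand}, $\ep\to0$ as $n_1,\dots,n_q\to\infty$. Moreover $\log(1/\ep)\lesssim\max_{\al\leq q}n_\al$. For $\al>q$, let $n_\al$ be a large fixed multiple of this maximum. Then \eqref{eps} holds for every $\al$.

For every $\al$ and $k\leq n_\al$, we have on $\D$
\begin{equation}\label{unif}
|\partial_\zeta f^k(y_\al)|\lesssim1,\qquad |Df^k(y_\al)|\asymp D_{\al,k}.
\end{equation}
Indeed, $v_k:=\partial_\zeta f^k(y_\al)$ satisfies $|v_{k+1}-Df\cdot v_k|\lesssim|\chi'|$. For $\al\leq q$ we go backwards from (W3) using Lemma \ref{expand}, and get $|v_k|\lesssim\Lambda^{k-n_\al}+|\chi'|$. For $\al>q$ we have $|v_k|\lesssim|\chi'|$ directly. By (W1), $\sum_{k\leq n_\al}(|v_k|+|\chi'|)\lesssim1$, which proves \eqref{unif}.

Combining \eqref{prod} and \eqref{unif}, we find $r_2>0$ with the following property. Let $r$ be small, let $k\leq n_\al$, and suppose that
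\begin{equation}\label{allow}
r\,\Pi_\al(r)D_{\al,k}\leq r_2.
\end{equation}
Then for every $\zeta$, the map $f^N$ sends $B(w_\al,5r)$ into the disk about $y_\al$ on which Lemma \ref{expand} controls $f^k$. In particular
\begin{equation}\label{upper}
|Df^{N+k}|\lesssim\Pi_\al(r)D_{\al,k}\quad\text{on }B(w_\al,5r).
\end{equation}

The next lemma is the main estimate. It says that an oscillation much larger than $\ep$ survives every passage near a critical point. The mechanism is that of backward contraction, see Rivera-Letelier \cite{RL}.

\begin{lem}\label{hole}
There is $C>0$ such that the following holds whenever $|\chi(0)|$ is small enough and $n_1,\dots,n_q$ are large enough. Let $\Delta\subset\frac12\D$ be a disk of radius at most $\ep$, and let $\Delta'$ be the concentric disk of half the radius. If a marked point $a:\Delta\to\P^1$ is passive on $\Delta$, then $\diam a(\Delta')\leq C\ep$.
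\end{lem}
\begin{proof}
Put $\delta:=\sup_n\diam f^n(a)(\Delta')$. If the lemma fails, there is a sequence of examples with $\chi(0)\to0$, $\ep\to0$ and $\delta/\ep\to\infty$. We pass to subsequences freely.

We first show that $\delta\to0$. Choose any iterate of $a$ in each example, and rescale $\Delta$ to $\D$. Let $p$ be a repelling periodic point of $g$. By \eqref{land}, each late term either avoids the continuation of $p$ or coincides with it. Using three such points and Montel's theorem, the sequence is normal. By Hurwitz's theorem, a non-constant limit would omit every $p$. These points are dense in $\P^1$, so all limits are constant. Hence $\delta\to0$.

Choose an iterate $b$ of $a$ with $\diam b(\Delta')\geq\delta/2$. We may assume that $b(\Delta')$ converges to a point $x$. For each fixed $k$,
$$\diam f^k(b)(\Delta')\geq\big(|Dg^k(x)|-o(1)\big)\,\delta/2-O(\ep).$$
So $|Dg^k(x)|\leq2$ for all $k$. By Lemma \ref{precrit}(a), the orbit of $x$ meets $\sC$. Replace $b$ by its iterate at the first such time. Then $E:=b(\Delta')$ converges to a point of $\sC$, and $\delta_1:=\diam E$ is at least a fixed multiple of $\delta$.

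Let $\zeta_1$ be the center of $\Delta$, and put $x_1:=b(\zeta_1)$. Choose $\al$ such that $w_\al(\zeta_1)$ is nearest to $x_1$, and set $r:=\max(\delta_1,|x_1-w_\al(\zeta_1)|)$. Then $r\to0$. By the triangle inequality,
$$\prod_{\be\sim\al}\max(\delta_1,|x_1-w_\be(\zeta_1)|)\asymp\Pi_\al(r).$$
By \eqref{prod}, the maps
$$z\mapsto\frac{f_{\zeta_1}^N(x_1+\delta_1z)-f_{\zeta_1}^N(x_1)}{\delta_1\Pi_\al(r)}$$
therefore converge to a non-constant polynomial. The sets $(\overline E-x_1)/\delta_1$ converge to a non-trivial continuum, on which this polynomial is not constant. Thus
\begin{equation}\label{lower}
\diam f^N_{\zeta_1}(E)\gtrsim\delta_1\Pi_\al(r).
\end{equation}

Let $k\leq n_\al$ be the largest integer satisfying \eqref{allow}, and put $G:=\Pi_\al(r)D_{\al,k}$. If $k<n_\al$, then $G\gtrsim1/r$. If $k=n_\al$, then \eqref{eps} gives $G\geq r/\ep\geq\delta_1/\ep$. In both cases $G\to\infty$. By \eqref{lower} and Lemma \ref{expand},
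$$\diam f_{\zeta_1}^{N+k}(E)\gtrsim G\delta_1.$$

It remains to let the parameter move. Consider
$$\Theta(\zeta,\xi):=f_\zeta^{N+k}(w_\al(\zeta)+\xi),\qquad\zeta\in\D,\ |\xi|<5r.$$
By \eqref{upper}, $|\partial_\xi\Theta|\lesssim G$. So $\Theta$ stays within $O(r_2)$ of $\Theta(\zeta,0)$, which is uniformly Lipschitz by \eqref{unif}. If $r_2$ is small, Cauchy's estimate gives $|\partial_\zeta\Theta|\lesssim1$ on $\frac12\D$. For $\zeta\in\Delta'$ we have $|\zeta-\zeta_1|\leq\ep$ and $|w_\al(\zeta)-w_\al(\zeta_1)|\lesssim\ep$. Hence
$$d\big(f_\zeta^{N+k}(b(\zeta)),f_{\zeta_1}^{N+k}(b(\zeta))\big)\lesssim G\ep=o(G\delta_1).$$
It follows that $\diam f^{N+k}(b)(\Delta')\gtrsim G\delta_1$. This eventually exceeds $\delta$, a contradiction.
\end{proof}

A leading index produces holes of size comparable to $\ep$. For one critical point, this is the classical estimate for small Mandelbrot sets \cite{EE,McM}. Comparing it with Lemma \ref{hole} gives the following.

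\begin{lem}\label{match}
There are $C,M>1$, depending only on $\eta$, with the following property. For each $\psi\in\sL_\eta$ there are $\al\leq q$ and $c\in\sC$ such that, if $\zeta_0\in\frac12\D$ and $g^k(\psi_\al(\zeta_0))=c$, then
$$|(g^n\circ\psi_\be)'(\zeta_0)|\leq CM^{2k}\quad\text{for all }n\geq0\text{ and }\be\leq q.$$
\end{lem}
\begin{proof}
Take windows whose pictures converge to $\psi$ and that have a common leading index $\al$. Let $c$ be the value of $w_\al$ at $t=0$. Let $M$ be a large bound for the first derivatives of $f$. Put $R_\zeta:=f_\zeta^{N+n_\al+k}$. By Hurwitz's theorem, late windows contain points $\zeta_1\to\zeta_0$ at which $R_{\zeta_1}$ fixes $w_\al$.

For $r\leq\ep$ we have $\Pi_\al(r)D_{\al,n_\al}\leq r/\ep$. So \eqref{upper} gives $|DR_\zeta|\lesssim M^kr/\ep$ on $B(w_\al,r)$. Choose $r\asymp M^{-k}\ep$ so that this derivative is at most $1/2$. The $\zeta$-derivative of $R_\zeta(w_\al)-w_\al$ is $O(M^k)$. Hence $|R_\zeta(w_\al)-w_\al|<r/2$ on a disk $\Delta$ about $\zeta_1$ of radius $s\asymp M^{-2k}\ep$, with $s\leq\ep$.

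For $\zeta\in\Delta$, the map $R_\zeta$ is a contraction of $B(w_\al,r)$. Thus $y_\al$ is attracted, and by (H2) each $y_\be$ is passive on $\Delta$. Lemma \ref{hole} and Cauchy's estimate bound the derivative of $f^{n_\be+n}(y_\be)$ at $\zeta_1$ by $O(\ep/s)=O(M^{2k})$. Now pass to the limit.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rigid} when $J=\P^1$]
Let $\psi^{(j)}\to\psi$ be a sequence of counterexamples. We may assume that Lemma \ref{match} gives the same $\al$ and $c$ for all $j$. Fix $\be$, and consider $\sigma_j:=\psi_\be^{(j)}\circ(\psi_\al^{(j)})^{-1}$ on a small disk $U$ about $\psi_\al(0)$. It suffices to show that this convergent sequence is eventually constant.

Take a disk $U'\Subset U$, and put $A_k:=U'\cap g^{-k}(c)$. By Lemmas \ref{match} and \ref{precrit}(a), there is an integer $K_1$ such that
\begin{equation}\label{target}
\sigma_j(A_k)\subset g^{-K_1(k+1)}(Q)\quad\text{for all }k\text{ and all large }j.
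\end{equation}
Suppose that $\sigma_j=\sigma_{j'}$ on $A_k$. The Schwarz lemma shows that they differ on $U'$ by $O(\vartheta^{\#A_k})$, for a fixed $\vartheta<1$. By Lemma \ref{precrit}(b) and (c), there is $k_0$ such that, for $k\geq k_0$, this is less than the distance between distinct points of $g^{-K_1(k+2)}(Q)$. Then \eqref{target} forces $\sigma_j=\sigma_{j'}$ on $A_{k+1}$.

For large $j,j'$ the two maps agree on $A_{k_0}$, again by \eqref{target}. So they agree on infinitely many points of $U'$, and they are equal.
\end{proof}

\section{Construction of a horseshoe}\label{sechorse}

A \emph{zoom} of a tuple $\psi$ over a disk $D(\zeta,s)\Subset\D$ is a tuple of the form
$$z\mapsto\big(g^{k_\al}(\psi_\al(\zeta+sz))\big)_\al,\qquad k_\al\geq0.$$
It is \emph{$\eta$-safe} if $g^k\circ\psi_\al(\overline{D(\zeta,s)})$ is at distance larger than $\eta$ from $\sC$ for all $k<k_\al$. For balanced $\psi$, it is \emph{$\kappa$-good} if $\zeta\in J_\psi$, $s\leq1/10$, and its components are injective near $\overline\D$, with derivative smaller than $1/2$ on $\overline\D$ and larger than $\kappa$ at $0$.

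A good zoom is $\eta$-safe for some $\eta>0$. A good $\eta$-safe zoom of an element of $\sL_\eta$ lies in $\sL_\eta$, as one sees by zooming the approximating windows.

We will use two consequences of Hurwitz's theorem. First, a limit of balanced tuples with $0\in J_\psi$ is balanced if its components are non-constant. Second, a $\kappa$-good $\eta$-safe zoom persists for nearby balanced tuples, after a small move of its center.

\begin{lem}\label{zoom}
There is $\kappa>0$ such that every balanced $\psi$ has a $\kappa$-good zoom inside every disk meeting $J_\psi$.
\end{lem}
\begin{proof}
Since $g$ is PCF, there are $r_0,d_0$ such that, for $y\in J$, each component of $g^{-n}(B(y,r_0))$ is a small topological disk on which $g^n$ has degree at most $d_0$. For $x\in J$, let $W_n$ be the component of $g^{-n}(B(g^n(x),r_0))$ containing $x$. Its conformal radius $s_n$ at $x$ tends to $0$, and $s_{n+1}\gtrsim s_n$ by the Schwarz lemma.

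Choose $\zeta\in J_\psi$ in the given disk such that no $\psi_\al'(\zeta)$ vanishes, and let $s$ be small. For $x=\psi_\al(\zeta)$, let $k_\al$ be the last $n$ for which $s_n$ exceeds a large fixed multiple of $s|\psi_\al'(\zeta)|$. By Koebe's theorem, each component of the resulting zoom has the form $B\circ\vartheta$. Here $B:\D\to B(y,r_0)$ is proper of degree at most $d_0$ with $B(0)=y\in J$, and $\vartheta:\D\to\D$ is univalent, fixes $0$, and has $|\vartheta'(0)|$ bounded below in terms of $g$ alone. Such maps form a compact family $\sF$ of non-constant maps.

Each balanced tuple in $\sF^q$ has a $\kappa$-good zoom for some $\kappa>0$: restrict it to a small disk about a point of its preimage of $J$ where no derivative vanishes. These tuples form a compact set, so a single $\kappa$ works for all of them. A zoom of a zoom is a zoom, and the lemma follows.
\end{proof}

\begin{pro}\label{horse}
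There are $\eta>0$ and $\hat\psi\in\sL_\eta$, with injective components and $\hat\psi_\al(0)\in J$, such that $\psi(z):=\hat\psi(3z/4)$ has the following properties. We have $|\psi_\al'|\leq1/2$. There are maps $h_0,h_1$, univalent near $\overline\D$ and with $|h_i'|\leq1/4$, that send $\overline\D$ to disjoint subsets of $\frac23\D$, and there are integers $k_{\al,i}\geq1$, such that
$$g^{k_{\al,i}}\circ\psi_\al\circ h_i=\psi_\al.$$
For $k<k_{\al,i}$, the set $g^k\circ\psi_\al\circ h_i(\overline\D)$ is at distance larger than $\eta$ from $\sC$.
\end{pro}
\begin{proof}
Let $\sK$ be the set of balanced tuples with $0\in J_\psi$ whose components are injective, with $|\psi_\al'|\leq1/2$ and $|\psi_\al'(0)|\geq\kappa$. It is compact. By Lemma \ref{zoom}, each element of $\sK$ has two $\kappa$-good zooms over disjoint closed disks in $\frac12\D$, and these zooms lie in $\sK$. By compactness we can choose them all $\eta$-safe for a single $\eta$. After decreasing $\eta$, Lemmas \ref{first} and \ref{zoom} show that $\sK\cap\sL_\eta\neq\emptyset$. So we get an infinite binary tree of tuples in the compact set $\sK\cap\sL_\eta$.

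By Proposition \ref{rigid}, we can color this set with finitely many colors so that two tuples of the same color differ, on $\frac45\D$, by a reparametrization $C^1$-close to the identity. Choose a vertex $\hat\psi$ whose subtree uses the fewest colors. The subtrees of its two children use the same colors, so each contains a vertex with the color of $\hat\psi$. Thus $\hat\psi$ is a reparametrization of two of its own zooms, over disjoint disks in $\frac12\D$ of radius at most $1/10$. Rescaling by $3/4$ gives the statement.
\end{proof}

\section{From the horseshoe to relations}\label{secprop}

We fix $\psi,h_i,k_{\al,i}$ as in Proposition \ref{horse}, possibly keeping only some of the indices $\al$. In Sections \ref{subprop} and \ref{subalg} the base $X$ can have any dimension, and $f_{t_0}=g$.

\subsection{Propagation through the scales}\label{subprop}
For $t$ near $t_0$, define univalent maps $\gamma_{\al,i,t}:\D\to\frac34\D$, close to $h_i$, by
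$$f_t^{k_{\al,i}}\circ\psi_\al\circ\gamma_{\al,i,t}=\psi_\al.$$
For $\omega\in\{0,1\}^\N$, let $x_{\al,\omega}(t):=\lim_n\gamma_{\al,\omega_1,t}\circ\dots\circ\gamma_{\al,\omega_n,t}(0)$. Let $L_{\al,t}:\D\to\C$ be the Koenigs function of $\gamma_{\al,0,t}$, normalized to equal $1$ at the fixed point of $\gamma_{\al,1,t}$. It is univalent, and at $t_0$ it does not depend on $\al$. Hence
$$S_{\al,t}:=L_{\al,t}^{-1}\circ L_{1,t}$$
is defined on $\frac45\D$ for $t$ near $t_0$, and is holomorphic in $t$.

A \emph{normalized disk} is a holomorphic map $\chi:\D\to X$, together with marked points $a_\al$, such that $a_1\circ\chi=\psi_1$. Its \emph{errors} are
$$e_r:=\max_\al\sup_{r\D}d(a_\al\circ\chi,\psi_\al).$$
If $\chi(\D)$ is close to $t_0$, Rouch\'e's theorem gives maps $\tilde h_i$, $C^1$-close to $h_i$, such that $\chi\circ\tilde h_i$ and the marked points $f^{k_{\al,i}}(a_\al)$ again form a normalized disk. We call these two disks the \emph{children}. As $\chi\to t_0$ and $e_{3/4}\to0$, we have
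\begin{equation}\label{child}
f^{k_{\al,i}}(a_\al)\circ\chi\circ\tilde h_i\to\psi_\al\quad\text{in }C^1(\overline\D).
\end{equation}

\begin{defi}
A class $\sW$ of normalized disks is \emph{rigid} if:
\begin{enumerate}
\item[(R1)] it contains the children of each member with $\chi(\D)$ close enough to $t_0$ and $e_{3/4}$ small enough;
\item[(R2)] for some $\delta>0$, we have $e_{3/4}\to0$ along every sequence in $\sW$ with $\chi\to t_0$ and $e_1\leq\delta$.
\end{enumerate}
\end{defi}

\begin{pro}\label{propag}
Let $\sW$ be rigid. There is a neighborhood $V$ of $t_0$ such that every member with $\chi(\D)\subset V$ and $e_1\leq\delta$ satisfies, for all $\al,i$ and all $t\in\chi(\frac34\D)$,
\begin{equation}\label{ident}
\begin{aligned}
S_{\al,t}\circ\gamma_{1,i,t}&=\gamma_{\al,i,t}\circ S_{\al,t},\\
a_\al(t)&=\psi_\al\circ S_{\al,t}\circ\psi_1^{-1}(a_1(t)).
\end{aligned}
\end{equation}
\end{pro}
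\begin{proof}
By (R1) and \eqref{child}, choose a small $\delta'$ and a small $V$ so that $e_{3/4}\leq\delta'$ implies that both children lie in $\sW$ and have $e_1\leq\delta$. By (R2), shrink $V$ so that $e_1\leq\delta$ implies $e_{3/4}\leq\delta'$. Then all descendants $(\chi^w,a^w_\al)$, indexed by finite binary words $w$, have $e_{3/4}\leq\delta'$.

Along each $\omega\in\{0,1\}^\N$ the descendants shrink to a parameter $t_\omega$. Since $\chi$ is injective, these parameters form a Cantor set in $\chi(\frac34\D)$. We claim that
\begin{equation}\label{itin}
a_\al^w(t_{w\omega})=\psi_\al\big(x_{\al,\omega}(t_{w\omega})\big).
\end{equation}
Indeed, put $t=t_{w\omega}$ and $z_j:=\psi_\al^{-1}(a_\al^{w\omega_1\dots\omega_j}(t))$. For $i=\omega_{j+1}$, the point $z_j$ is close to $h_i(z_{j+1})$, and $f_t^{k_{\al,i}}(\psi_\al(z_j))=\psi_\al(z_{j+1})$. So $z_j=\gamma_{\al,i,t}(z_{j+1})$, which proves \eqref{itin}.

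Now fix $\omega$, put $t=t_\omega$, and let $w$ run through the initial words of $\omega$. Then $\chi^w\to t$. A subsequence of $\psi_\al^{-1}\circ a_\al^w\circ\chi^w$ converges on $\frac34\D$ to a map $S$ close to the identity. By \eqref{itin} for the indices $1$ and $\al$, we have $S(x_{1,\omega'}(t))=x_{\al,\omega'}(t)$ for every $\omega'$. So $S\circ\gamma_{1,i,t}=\gamma_{\al,i,t}\circ S$ on a Cantor set, hence everywhere. Uniqueness of Koenigs functions gives $S=S_{\al,t}$.

Together with \eqref{itin} for the empty word, this proves \eqref{ident} at every $t_\omega$. Both identities are holomorphic in $t$, so they hold on $\chi(\frac34\D)$.
\end{proof}

\subsection{Algebraicity}\label{subalg}
The next lemma is a variant of extension theorems of Buff--Epstein \cite{BE07} and Inou \cite{Ino}, see also \cite[Section 4]{JXlocal}. We include a proof.

\begin{lem}\label{alg}
Assume that $F=f_t$ is non-exceptional and that the first line of \eqref{ident} holds for $i=0,1$. Then the curve $z\mapsto(\psi_1(z),\psi_\al(S_{\al,t}(z)))$ lies in a relation for $F$.
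\end{lem}
\begin{proof}
The irreducible germs of analytic curves in $\P^1\times\P^1$ form a disconnected Riemann surface. Let $\sR$ be the component containing our curve, and let $\iota_1,\iota_2:\sR\to\P^1$ be the two coordinates. The maps $F^{k_{1,i}}\times F^{k_{\al,i}}$ induce commuting holomorphic maps $G_i:\sR\to\sR$ with finite fibers. The fixed points of the $\gamma_{1,i,t}$ give repelling fixed points $o_i$ of $G_i$, with $o_0\neq o_1$. So $\sR$ is not hyperbolic. If it is compact, then our curve is algebraic.

Otherwise $\sR$ is $\C$ or $\C^*$, and the $G_i$ are polynomials or monomials respectively. Suppose that $G_0$ has degree one. Then $\sR=\C$, and we may write $G_0(z)=\lambda z$ with $|\lambda|>1$. Commutation forces $G_1$ to be linear, which contradicts $o_0\neq o_1$. So near each puncture, $G_0^2$ has the form $z\mapsto z^e$ with $e\geq2$ in a B\"ottcher coordinate.

The measure $\iota_j^*\mu_F$ is proportional to its pull-back by each $z\mapsto z^{e^n}$. Hence it is invariant under all rotations of order $e^n$. If it were non-zero near the puncture, these rotations would give infinitely many local symmetries of $\mu_F$ converging to the identity, against Theorem \ref{levin}. So $\iota_j$ omits the Julia set near the puncture, and it extends by Picard's theorem. Our curve is again algebraic.

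Finally $\deg G_0=d^{k_{1,0}}=d^{k_{\al,0}}$. So $k_{1,0}=k_{\al,0}$, and the algebraic curve is a relation.
\end{proof}

\subsection{The case of a disk}
\begin{proof}[Proof of Theorem \ref{disk}]
Let $c,c'\in I$. We may number the $y_\al$ so that $y_1=f^N(c)$, and take $\al$ with $y_\al=f^N(c')$. Let $\sW$ be the class of normalized disks that are $\eta$-windows, with $a_\be=f^{n_\be}(y_\be)$ and $n_\be\geq k_{\be,0},k_{\be,1}$ for all $\be$.

This class satisfies (R1). Indeed, (W1) passes to the children because $|\tilde h_i'|\leq1/2$, while (W2) and (W3) follow from Proposition \ref{horse} and \eqref{child}. It satisfies (R2) by Proposition \ref{rigid}, in which $h$ is now the identity.

Take windows whose pictures $\phi$ converge to $\hat\psi$, and precompose them with $\phi_1^{-1}\circ\psi_1$. This gives members of $\sW$ such that
\begin{equation}\label{start}
\chi\text{ is defined near }\overline\D,\qquad\chi\to0,\qquad e_1\to0.
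\end{equation}
By Proposition \ref{propag} and Lemma \ref{alg}, the pair $(a_1(t),a_\al(t))$ lies on a relation for all $t$ in a non-empty open set. The same then holds for $(c(t),c'(t))$. We conclude by Lemma \ref{rel}(a).
\end{proof}

\section{Proof of the main theorems}\label{secmain}

For the induction we allow $X$ to be a connected normal complex space. The currents and the set $\sS(X)$ are then taken on its regular part.

\begin{defi}
A family over $X$ is \emph{admissible} if:
\begin{enumerate}
\item[(A1)] $X\to\sM_d$ has discrete fibers and no $f_t$ is exceptional;
\item[(A2)] at no parameter of $\sS(X)$ is a free critical point attracted;
\item[(A3)] at some PCF parameter, all free critical points lie in the Julia set.
\end{enumerate}
\end{defi}

Given (A2), any PCF parameter in $\sS(X)$ satisfies (A3). It then does so for every subfamily through it.

\begin{lem}\label{inherit}
Assume (A2) and $m\geq2$. Let $u\not\equiv0$ be a landing function of a critical point, and let $X'$ be the normalization of an irreducible component of $\{u=0\}$. Then the family over $X'$ satisfies (A2).
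\end{lem}
\begin{proof}
Otherwise a free critical point is attracted on an open set meeting $\sS(X')$. Since $X$ is normal, both $X$ and $\{u=0\}$ are smooth off a proper analytic subset of $X'$. By Theorem \ref{supp}, our open set contains such a smooth point that is transversal in $X'$. It is an isolated common zero in $X$ of $u$ and $m-1$ other landing functions. So it belongs to $\sS(X)$, which contradicts (A2).
\end{proof}

\begin{thm}\label{adm}
An admissible family is special and has $\mu_{\bif}\neq0$.
\end{thm}
\begin{proof}
By (A1) and Thurston's theorem, there is a free critical point. If $m=1$, then $X$ is smooth and $\sS$ is the union of the $\sB(c_i)$. Theorem \ref{disk} applies to the set of all free critical points, and $\mu_{\bif}\neq0$ by \eqref{land}. Now let $m\geq2$, and assume the theorem in lower dimensions.

\smallskip
\emph{Step 1: There is a transversal PCF parameter.}
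Let $u$ be the landing function of a free critical point at the parameter in (A3). By Lemma \ref{inherit}, the normalization $X'$ of a component of $\{u=0\}$ through that parameter is admissible. By induction and Lemma \ref{special}(b), it contains a PCF parameter $t'$ that is transversal in $X'$, and at which $X$ and $\{u=0\}$ are smooth. By Theorem \ref{supp}, $t'\in\sS(X)$. In particular $\mu_{\bif}\neq0$.

The function $u$ may vanish with multiplicity. However, any one of the other $m-1$ landing functions at $t'$ has a non-zero differential. Repeating the argument with this function in place of $u$, we obtain a PCF parameter that is transversal in $X$.

\smallskip
\emph{Step 2: A sequence of special hypersurfaces.}
Let $t_0$ be any PCF parameter transversal for $c_1,\dots,c_m$. Use the landing functions $u_1,\dots,u_m$ as coordinates on a small polydisk, and let $Y_j$ be the $j$-th axis. By Lemma \ref{inherit}, applied repeatedly, each $Y_j$ is admissible and hence special.

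Let $p(t)$ be the periodic point on which $c_m$ lands, and $\lambda(t)$ its multiplier. Let $z(t)\neq0$ be the linearizing coordinate of another repelling periodic point near $p(t)$. For large $k$, the set
$$H_k:=\{u_m=\lambda^{-k}z\}$$
is a graph over the first $m-1$ coordinates, on which $c_m$ lands on a repelling cycle. These graphs converge to $\{u_m=0\}$ and are disjoint from it. The points $t_k:=H_k\cap Y_m$ are transversal and tend to $t_0$. By Lemma \ref{special}(b) for $Y_m$, they are PCF for large $k$. So $H_k$ is admissible, and by induction it is special.

\smallskip
\emph{Step 3: A critical point $c$ that is free on $Y_j$ is related to $c_j$ on $X$.}
We may assume that $j=1$ and $c\neq c_1$. The current $T_c$ restricts non-trivially to $Y_1$. By continuity of potentials, it does so to the curve $H_k\cap\{u_2=\dots=u_{m-1}=0\}$ for large $k$. The currents $T_2,\dots,T_{m-1}$ vanish on this curve. So Lemma \ref{special}(a) gives $\theta_k>0$ such that
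\begin{equation}\label{propo}
T_c=\theta_kT_1\quad\text{on }H_k.
\end{equation}

Apply Proposition \ref{horse} on $Y_1$. Keep only the two indices for which $y_1=f^N(c_1)$ and $y_2=f^N(c)$. Let $\sW$ be the class of normalized disks contained in one of these $H_k$, with $a_1$ an iterate of $c_1$ and $a_2$ an iterate of $c$. It clearly satisfies (R1).

To check (R2), we pass from proportional currents to symmetries of $\mu_g$, as in \cite[Section 7]{JXcurves}. Let $\phi$ be a limit of $a_2\circ\chi$ along a sequence with $\chi\to t_0$ and $e_1\leq\delta$. Since $T_f$ has continuous potentials, $\chi^*T_{a_1}\to\psi_1^*\mu_g$ and $\chi^*T_{a_2}\to\phi^*\mu_g$. For small $\delta$ both limits are non-zero, and by \eqref{propo} they are proportional. So $\phi\circ\psi_1^{-1}$ pulls $\mu_g$ back to a multiple of itself, and it is $\delta$-close to $\psi_2\circ\psi_1^{-1}$. If $\delta$ is small enough, Theorem \ref{levin} forces $\phi=\psi_2$. Thus $\sW$ is rigid.

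Let $V$ be given by Proposition \ref{propag}. By \eqref{start}, there is a normalized disk in $Y_1\cap V$, defined near $\overline\D$, with $e_1<\delta/2$. Fix its marked points $a_1,a_2$. Near this disk, $(a_1,u_2,\dots,u_m)$ is a coordinate system. In these coordinates let $W$ be the product of $\psi_1(\frac34\D)$ with a small polydisk. For large $k$, fixing $u_2,\dots,u_{m-1}$ slices $H_k$ into members of $\sW$ that lie in $V$ and have $e_1\leq\delta$.

So \eqref{ident} holds on $H_k\cap W$ for all large $k$, with the same $a_1,a_2$. These identities are holomorphic and the $H_k$ accumulate in $W$, so they hold on $W$. By Lemmas \ref{alg} and \ref{rel}(a), $c$ is related to $c_1$.

\smallskip
\emph{Step 4: Conclusion.}
Let $c$ be free on $X$, with landing function $u\not\equiv0$ at $t_0$. If $c$ is free on $Y_m$, Step 3 applies. Otherwise $u(t_k)=0$ for large $k$. Since $u\not\equiv0$, there is a large $k$ with $u\not\equiv0$ on $H_k$. By \eqref{land}, $c$ is free on $H_k$. By Lemma \ref{special}(a), $T_c$ is a positive multiple of $T_j$ on $H_k$ for some $j<m$. The $j$-th axis at the transversal PCF parameter $t_k$ lies in $H_k$, so $c$ is free on that axis. Step 3, applied at $t_k$, shows that $c$ is related to $c_j$. Hence the family is special.
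\end{proof}

\begin{proof}[Proof of Theorem \ref{attr}]
If the conclusion fails, then a small neighborhood of $t_0$ is admissible. By Theorem \ref{adm} the family is special.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{supp} and Lemma \ref{special} show that (ii) implies (iii) and the last assertion. Clearly (iii) implies (i).

Assume (i). Every holomorphic function defined near a point of $\sS\cap W$ and vanishing at the PCF parameters is zero, because $\mu_{\bif}$ gives no mass to proper analytic subsets. Suppose that a free critical point $c$ is attracted to the cycle of $p(t)$ at some parameter of $\sS\cap W$. The multiplier of $p$ vanishes at nearby PCF parameters, hence identically. Moving the parameter within $\sS$, we may assume that the local degree of the return map at $p$ is locally constant. Then, for all nearby parameters, $p$ is the only preperiodic point in a fixed disk. Some iterate of $c$ lies in this disk. It equals $p$ at the PCF parameters, hence identically, which is a contradiction.

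So no free critical point is attracted on $\sS\cap W$. Since $\mu_{\bif}\neq0$, the exceptional parameters and the positive-dimensional fibers of $X\to\sM_d$ lie in a proper analytic subset. Choose a PCF parameter $t_0\in\sS\cap W$ outside this subset. Theorem \ref{attr}, applied near $t_0$, gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{loci}]
Write $\sB$ for the common locus. Every critical point with locus $\sB$ lands on a repelling cycle at $t_0$, with a non-zero landing function. In a coordinate ball centered at $t_0$, these critical points therefore remain free on almost every line through $t_0$. Take them as the set $I$ on such a line. Conditions (H1) and (H3) hold. If one element of $I$ is attracted at $t$, then $t\notin\sB$, so (H2) holds too.

By Theorem \ref{disk} and Lemma \ref{rel}(b), the pair $(c_1(t),c_2(t))$ lies on a relation for almost every $t$ in the ball. We conclude by Lemma \ref{rel}(a) and (c).
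\end{proof}

\end{document}
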